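\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\cost}{\mathfrak{c}}
\newcommand{\eps}{\varepsilon}

\subjclass[2020]{Primary 60K35; Secondary 60J05, 60J80, 82C40}
\keywords{Mixing times; cutoff phenomenon; exchange models; non-reversible Markov chains}

\begin{document}

\title[Universal total variation cutoff for redistribution models]{A universal total variation cutoff\\ for mean-field redistribution models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conserved energy is shared among $n$ particles by repeatedly choosing two of them and splitting their total in random proportions $X$ and $1-X$. We prove that this chain has a total variation cutoff from worst-case initial data whenever $X$ is symmetric, has an almost everywhere continuous density, and has some finite negative moment. In this generality the chain is not reversible and its stationary law is unknown. The cutoff occurs at time $n\log n/(2\gamma)$, where $\gamma=\max_{\theta>0}(1-2\E[X^\theta])/\theta$. This is the time at which the largest fragment of a Dirac mass becomes microscopic, and it is always more than $2.6$ times the Wasserstein cutoff time. The proof dissolves large discrepancies between two copies of the chain by relabeling particles, and removes the remaining ones by small changes of the redistribution variables.
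\end{abstract}

\maketitle

\section{Introduction}

Random pairwise exchanges of a conserved quantity are among the simplest mechanisms of relaxation to equilibrium. They appear in Kac's approach to kinetic theory \cite{Kac}, in models of heat conduction \cite{KMP,GKS}, and in models of wealth distribution \cite{MT}. When the initial state is singular, it is natural to ask how long relaxation takes and whether it is abrupt, that is, whether there is a cutoff.

For mean-field models and the Wasserstein distance, Caputo, Quattropani and Sau \cite{CQS} gave a universal answer, extending the result of Chatterjee, Diaconis, Sly and Zhang \cite{CDSZ} on repeated averages. Cutoff holds for every symmetric non-degenerate redistribution law, at an entropic time. They left the total variation distance as an open problem, even for the reversible models with Beta redistribution. Jain and Mizgerd \cite{JM} have since proved total variation cutoff for Kac's walk on the sphere started from a coordinate vector, which corresponds to the law $\mathrm{Beta}(\frac12,\frac12)$.

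For a general redistribution law there is no formula for the equilibrium and no reversibility, so the usual spectral and entropy methods have nothing to start from. In this paper we show that the total variation cutoff is nevertheless universal, and we find its location.

\subsection{Stochastic redistribution models}

Let $\Delta=\{\eta\in\R_+^n:\sum_x\eta(x)=n\}$, so that the mean energy per particle is one. We call the indices $x\in\{1,\dots,n\}$ \emph{sites}. At each time $t\in\mathbb N$, an ordered pair $(x,y)$ of distinct sites is drawn uniformly, together with an independent copy of a random variable $X\in[0,1]$, and the configuration is updated by
\begin{equation}\label{eq:update}
(\eta(x),\eta(y))\mapsto\big(X(\eta(x)+\eta(y)),\,(1-X)(\eta(x)+\eta(y))\big).
\end{equation}
This is the \emph{stochastic redistribution model} (SRM) of \cite{CQS}. It is the only one of the three families studied there with a non-degenerate equilibrium, and hence the one for which total variation is a meaningful distance. We assume:
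\begin{itemize}
\item \emph{Symmetry:} $X$ and $1-X$ have the same law.
\item \emph{Regularity:} $X$ has a density $f$ that is continuous at almost every point, and $\E[X^{-\kappa}]<\infty$ for some $\kappa>0$.
\end{itemize}
The density may be unbounded or vanish on intervals, and no modulus of continuity is required. By \cite[Proposition 1.1]{CQS} the ch(ain has a unique stationary law $\pi=\pi_n$, which is therefore exchangeable.

\subsection{Main results}

Write $\mu_t^{\eta_0}$ for the law at time $t$ of the chain started at $\eta_0$, and
\[
d(\eta_0,t)=\|\mu_t^{\eta_0}-\pi\|_{\TV},\qquad d(t)=\sup_{\eta_0\in\Delta}d(\eta_0,t).
\]
Both are non-increasing in $t$. Define
\begin{equation}\label{eq:gamma}
\lambda(\theta)=1-2\E[X^\theta],\qquad \gamma=\max_{\theta>0}\frac{\lambda(\theta)}{\theta},\qquad t_*=\frac{n\log n}{2\gamma}.
\end{equation}

\begin{theorem}\label{thm}
Let $X$ satisfy the symmetry and regularity assumptions. For every $\eps\in(0,1)$,
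\[
\lim_{n\to\infty}d\big(\lfloor(1-\eps)t_*\rfloor\big)=1,\qquad \lim_{n\to\infty}d\big(\lceil(1+\eps)t_*\rceil\big)=0.
\]
The same holds with $d(t)$ replaced by $d(n\delta_{x_0},t)$, for any site $x_0$.
\end{theorem}

The Wasserstein cutoff of \cite{CQS} takes place at $t_{\rm ent}=n\log n/(2\mathfrak h)$, with $\mathfrak h=\E[-2X\log X]=\lambda'(1)$. The following bounds compare the two times. They are also used in the proof of the theorem.

\begin{proposition}\label{prop:exp}
The maximum in \eqref{eq:gamma} is attained at some $\theta_*\in(2,3)$, and
\[
0.5\,\lambda(2)<\gamma\le0.525\,\lambda(2),\qquad t_*>2.6\,t_{\rm ent}.
\]
Moreover $\lambda(2)\le\frac12$, $\lambda(\theta_*)\le\frac34$, and $\lambda(\theta_0)\ge\frac12\lambda(2)$ for $\theta_0=\log_2(8/3)=1.4150\ldots$
\end{proposition}

\subsection{Remarks, related work, and open problems}

For uniform $X$, the model is the Gibbs sampler on the simplex of \cite[Section 13.1.4]{AF}, whose mixing time was shown by Smith \cite{Smith} to be of order $n\log n$. In this case $t_*=\frac{3+2\sqrt2}{2}\,n\log n$, while $t_{\rm ent}=n\log n$. For $X\sim\mathrm{Beta}(\frac12,\frac12)$ one finds $t_*\approx3.89\,n\log n$, in agreement with \cite{JM}, where this constant was identified through a branching random walk. The earlier bounds of order $n\log n$ for Kac's walk are due to Pillai and Smith \cite{PS}.

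The main content of Theorem \ref{thm} lies outside the Beta family. Take for example $X$ uniform on $[\frac14,\frac34]$. An update of a pair whose energies have ratio greater than $3$ cannot be undone in one step, and such pairs are typically present at equilibrium by Lemma \ref{lem:stat}. Thus the chain is not reversible for large $n$. Some regularity of $X$ is necessary: if $X\equiv\frac12$ and $n$ is not a power of $2$, then $d(t)=1$ for all $t$.

Our lower bound uses the pile dynamics of \cite{CQS} and the classical law of large numbers for the maximum of a branching random walk. The upper bound builds on two known ideas. One is to plan a coupling using the graph of future updates, as in \cite{Smith,PS}. The other is to steer one copy by a small change of its driving noise, as in the asymptotic couplings of \cite{Hairer}. Three further ingredients give the sharp constant without any knowledge of $\pi$:
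\begin{itemize}
\item a dilution of discrepancies by relabeling;
\item a backward process that tells us early enough which sites must already agree;
\item a concluding electrical flow, which takes only $O(n)$ steps.
\end{itemize}

We do not determine the window or the profile of the cutoff. It is also open whether the theorem holds for every $X$ with a non-zero absolutely continuous part.

\subsection{Organization of the paper}

Section \ref{sec:dyn} constructs the coupling and describes the strategy. Section \ref{sec:prelim} collects the estimates on $\lambda$, on the stationary law, on the sequence of updated pairs, and on the labels. Section \ref{sec:proof} proves Theorem \ref{thm}.

\section{Discrepancy dynamics and proof strategy}\label{sec:dyn}

Fix $\eps\in(0,1)$ and $T=\lceil(1+\eps)t_*\rceil$. By Proposition \ref{prop:exp},
\begin{equation}\label{eq:T}
T\ge1.904\,n\log n,\qquad 2\lambda(2)T/n\ge1.9\log n.
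\end{equation}
We write ``whp'' for ``with probability $1-o(1)$'', and all $o(1)$ terms are uniform in the initial state. Constants $C$ depend only on the law of $X$. Constants $C_*$ may also depend on $\eps$ and on the parameters $\delta,c,K$ introduced below. We set $\langle v\rangle=\frac1n\sum_xv(x)$.

Let $(\xi_t)$ be a stationary SRM with updates $(x_t,y_t,X_t)$. Our aim is to steer a second copy, started at $\eta_0$, onto a permutation of $\xi_T$.

\subsection{Smooth updates and the core}

Since $f$ is almost everywhere continuous, it can be approximated from below by squares of smooth functions. Thus, with $p>0$ as small as we like, we can write
\[
f=(1-p)g+p\,g_0,
\]
where $g,g_0$ are symmetric probability densities, $\sqrt g\in C^1$, and $g$ is supported in $[b,1-b]$ for some $b>0$. We mark each update independently as \emph{smooth} with probability $1-p$, in which case $X_t$ has density $g$. Otherwise it is \emph{rough}, and $X_t$ has density $g_0$. The sequence of pairs and marks is the \emph{schedule}.

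Let $k,\ell$ be integers. They will be fixed, together with $p$, in Lemma \ref{lem:core}. Put $T_0=T-2\ell n$. The updates $T_0<t\le T$ form the \emph{final window}, which we split into two halves of equal length. Define:
\begin{itemize}
\item $S$, the set of sites involved in no rough update of the final window;
\item $S'$, the set of sites of $S$ that meet at least $k$ distinct sites of $S$ during the first half;
\item $G$, the graph on $S'$ in which two sites are adjacent if they meet during the second half.
\end{itemize}
The \emph{core} $U$ is the largest component of $G$, provided that three conditions hold: $|U|\ge0.99n$; no site is involved in more than $m_n=2\log n/\log\log n$ updates of the final window; and
\begin{equation}\label{eq:poinc}
\min_{z\in\R}\sum_{x\in U}(\varphi(x)-z)^2\le(\log n)^3\sum_{x\sim y\text{ in }U}(\varphi(x)-\varphi(y))^2\quad\text{for all }\varphi.
\end{equation}
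Otherwise we set $U=\emptyset$. Given its size, $U$ is a uniformly random set.

\subsection{Free and locked sites}

Let $Z_{T_0}=U^c$. We define $Z_t$ backward in time, giving each update $t\le T_0$ a type.
\begin{itemize}
\item \emph{Type 0:} neither updated site is in $Z_t$. Then $Z_{t-1}=Z_t$.
\item \emph{Type 1:} exactly one is in $Z_t$, and the update is smooth. Then $Z_{t-1}$ is obtained by removing that site.
\item \emph{Type 2:} both are in $Z_t$. Then $Z_{t-1}=Z_t$.
\item \emph{Type 3:} exactly one is in $Z_t$, and the update is rough. Then $Z_{t-1}$ is obtained by adding the other site.
\end{itemize}
Sites in $Z_t$ are \emph{locked} at time $t$, and the others are \emph{free}. The two copies will agree exactly on locked sites. Since $g$ and $g_0$ are symmetric, we may order the pair in types 1 and 3 so that $x_t$ is the site whose status changes.

\begin{lemma}\label{lem:forward}
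Conditionally on $|U|$ and on all the types, the updates can be generated forward in time as follows.
\begin{enumerate}
\item The set $Z_0$ is uniform among the sets of its size.
\item Given the past, the pair $(x_t,y_t)$ is uniform among pairs of sites outside $Z_{t-1}$ in types 0 and 1, and among pairs of sites in $Z_{t-1}$ in types 2 and 3. The site $x_t$ becomes locked in type 1 and free in type 3.
\item The variable $X_t$ is drawn independently, with density $f$ in types 0 and 2, $g$ in type 1, and $g_0$ in type 3.
\item At time $T_0$, the schedule of the final window is drawn from its conditional law given $U=Z_{T_0}^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
The conditioning fixes all the sizes $|Z_t|$. In the backward construction, the number of pairs compatible with $Z_t$ and with a given type depends only on $|Z_t|$. Hence all compatible sequences $(Z_t,x_t,y_t)_{t\le T_0}$ are equally likely, and the forward procedure also gives them equal probabilities. The type constrains the mark only in types 1 and 3. Finally, the final window influences the earlier types only through $U$.
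\end{proof}

For $t\le T_0$, let $\cF_t$ be generated by $\xi_0$, $|U|$, all the types, $Z_0$, and the updates up to time $t$. We call the schedule \emph{admissible} if
\begin{equation}\label{eq:adm}
Z_0=\emptyset,\qquad\max_{t\le T_0}|Z_t|\le\frac n{50},\qquad\sum_{t\le T_0\text{ not of type }0}e^{1.6(T-t)/n}\le n\log\log n.
\end{equation}
This event belongs to $\cF_0$.

\subsection{Discrepancy dynamics}

We now define vectors $a_t\ge0$ and $w_t$, vanishing on locked sites, and permutations $\sigma_t$. The second copy is meant to satisfy
\begin{equation}\label{eq:rep}
\eta_t(\sigma_t(x))=\xi_t(x)+a_t(x)+w_t(x).
\end{equation}
The vector $a_t$ holds the peaks, and $w_t$ is a diffuse remainder. Initially,
\[
B=\{x:\eta_0(x)>n^{0.1}\},\qquad a_0=\eta_0\one_B,\qquad w_0=\eta_0-a_0-\xi_0,\qquad\sigma_0=\mathrm{id}.
\]
Fix constants $0<c<1<K$, and let $h=n^{-0.96}$. We say that time $t$ is \emph{dense} if every subinterval of $[c,K]$ of length $h$ contains the energies $\xi_t(z)$ of at least three free sites $z$.

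The construction may \emph{halt}, after which $\sigma_t$ is frozen and $a_t,w_t$ are set to zero. It halts at time $0$ if the schedule is not admissible. Otherwise it proceeds as follows, with $(x,y)=(x_t,y_t)$.

\smallskip
\emph{Type 0.} Apply the linear map \eqref{eq:update}, with $X=X_t$, to $a$ and to $w$. If time $t-1$ is dense, then \emph{dilute} first $x$ and then $y$, each provided it is eligible. The site $x$ is \emph{eligible} if
\[
a(x)>0,\qquad\xi_t(x)\ge c,\qquad\xi_t(x)+a(x)\le K.
\]
To dilute $x$, put $z_0=x$. Let $z_1,\dots,z_m$ be the free sites other than $x_t,y_t$ whose energies lie in $[\xi_t(x),\xi_t(x)+a(x)]$, in increasing order of energy. Define a vector $u$, supported on these sites, by
\[
u(z_{i-1})=\xi_t(z_i)-\xi_t(z_{i-1})\quad(1\le i\le m),\qquad u(z_m)=\xi_t(x)+a(x)-\xi_t(z_m).
\]
Set $a(x)$ to zero. Move the values of $a$, $w$ and $\sigma$ cyclically, from $z_i$ to $z_{i-1}$ and from $z_0$ to $z_m$. Then add $u$ to $w$.

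This operation permutes the entries of $\xi+a+w$ in the same way as those of $\sigma$, so it preserves \eqref{eq:rep}. Since time $t-1$ is dense, $0\le u\le h$. Also $\sum_zu(z)\le K$, and so
\begin{equation}\label{eq:u}
\|u\|_2^2\le Kh.
\end{equation}

\emph{Type 1.} Halt if $a_{t-1}(x)+a_{t-1}(y)>0$. Otherwise put $w_t(x)=0$ and $w_t(y)=w_{t-1}(x)+w_{t-1}(y)$.

\smallskip
\emph{Types 2 and 3.} Nothing changes.

\smallskip
\emph{Final window.} Halt if $a_{T_0}\ne0$. Otherwise $w_{T_0}$ is supported on $U$ and has sum zero. Let $j$ be the electrical flow on the edges of $U$ with divergence $w_{T_0}$. By \eqref{eq:poinc},
\begin{equation}\label{eq:flow}
\|j\|_2^2\le(\log n)^3\|w_{T_0}\|_2^2.
\end{equation}
For each edge $xy$ of $U$, transfer the amount $j(x,y)$ from $w(x)$ to $w(y)$ at the first meeting of $x$ and $y$ in the second half. Make no other change to $w$. Then $w_T=0$.

\smallskip
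We call an update \emph{corrected} if it precedes halting and either has type 1, or lies in the final window and involves a site of $U$. Corrected updates are smooth. For such an update let $s=\xi_{t-1}(x)+\xi_{t-1}(y)$, and set
\begin{equation}\label{eq:shift}
\alpha_t=\frac{w_t(x)}s,\qquad\beta_t=\frac{w_{t-1}(x)+w_{t-1}(y)}s,\qquad X_t'=\frac{X_t+\alpha_t}{1+\beta_t}.
\end{equation}
Its \emph{cost} is $\cost_t=\min\{1,\alpha_t^2+\beta_t^2\}$. For all other updates set $X_t'=X_t$ and $\cost_t=0$. By induction, \eqref{eq:rep} holds until halting if the second copy uses the updates
\begin{equation}\label{eq:second}
(\sigma_{t-1}(x_t),\sigma_{t-1}(y_t),X_t').
\end{equation}

Let $\nu$ be the law of $\xi_T\circ\sigma_T^{-1}$. The evolution of $a$ and $\sigma$ never refers to $w$, so \emph{$\nu$ depends on $\eta_0$ only through $a_0$}. Moreover, the symmetrization of $\nu$ over all permutations of the sites is $\pi$.

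\begin{proposition}\label{prop:compare}
Let $\mathcal S$ be the event that the construction does not halt and $\sum_t\cost_t\le n^{-0.005}$. Then
\[
\|\mu_T^{\eta_0}-\nu\|_{\TV}\le\P(\mathcal S^c)+o(1).
\]
\end{proposition}

\begin{proof}
Abandon the corrections, that is, take $X_t'=X_t$, starting from the first update at which the accumulated cost would exceed $n^{-0.005}$. Let $\eta$ be driven by \eqref{eq:second}. On $\mathcal S$ we have $\eta_T=\xi_T\circ\sigma_T^{-1}$.

Reveal the randomness in the order of Lemma \ref{lem:forward}, recording $X_t'$ in place of $X_t$. The numbers $\alpha_t,\beta_t$ are known before $X_t$ is drawn, so no information is lost. Let $\widetilde\P$ be the law obtained by drawing $X_t'$, rather than $X_t$, with density $g$ at each correction that is carried out. All other conditional laws are unchanged. At these updates $\alpha_t,\beta_t=o(1)$, so $X_t=(1+\beta_t)X_t'-\alpha_t$ stays in $(0,1)$. The construction therefore makes sense under $\widetilde\P$.

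Under $\widetilde\P$, the process $\eta$ is an SRM. Indeed, each dilution permutes only free sites and is determined by the past. The definition of the core also commutes with permutations. Thus the sets $\sigma_t(Z_t)$ and the updates \eqref{eq:second} are generated exactly as in Lemma \ref{lem:forward}.

It remains to compare $\P$ and $\widetilde\P$. Let $L_t$ be the ratio of the conditional densities of $X_t'$ under $\widetilde\P$ and under $\P$. Let $A_t$ be the conditional $\P$-expectation of $\sqrt{L_t}$. As $\sqrt g$ is $C^1$ with compact support, $A_t\ge1-C\cost_t$. The product $\prod_t(\sqrt{L_t}/A_t)$ has $\P$-mean one, and $\prod_tA_t\ge1-Cn^{-0.005}$ surely. Hence the Hellinger affinity of $\P$ and $\widetilde\P$ is at least $1-Cn^{-0.005}$, and $\|\P-\widetilde\P\|_{\TV}=o(1)$.
\end{proof}

\subsection{Strategy of proof}

The main estimate for the upper bound is the following.

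\begin{proposition}\label{prop:cost}
For every sufficiently small $\delta>0$, one can choose $c$ and $K$ so that $\P(\mathcal S^c)\le\delta+o(1)$, uniformly in $\eta_0\in\Delta$.
\end{proposition}

We explain the role of dilution, ignoring factors $n^{o(1)}$. If two copies use the same updates, their squared Euclidean distance can be as large as $n^2e^{-2\lambda(2)t/n}$. Since $\gamma>\lambda(2)/2$, this is still polynomially large at time $t_*$, so small corrections cannot succeed on their own.

A dilution replaces a discrepancy of order one by one of squared norm $O(h)$. For $1<\theta\le3$, the number of undiluted peaks is at most $n^\theta e^{-2\lambda(\theta)t/n}$. With $\theta=\theta_*$, this shows that the peaks disappear at time $t_*$. With $\theta=\theta_0$, it shows that the diluted remainder has squared norm at most $hn^{2\theta_0}e^{-2\lambda(2)t/n}$. This is polynomially small at $t_*$, because $2\theta_0-0.96<1.9$.

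Propositions \ref{prop:compare} and \ref{prop:cost} give mixing up to a permutation. The labels are restored in Lemma \ref{lem:labels}.

\section{Preliminary facts and main tools}\label{sec:prelim}

\subsection{Proof of Proposition \ref{prop:exp}}

By symmetry, $\lambda(\theta)=\E[2X(1-X^{\theta-1})]$. In particular $\lambda(2)\le\frac12$. Let $Y$ have density proportional to $y(1-y)f(y)$, so that $\E[Y]=\frac12$. For $\theta>1$,
\[
\frac{\lambda(\theta)}{\lambda(2)}=\E\left[\frac{1-Y^{\theta-1}}{1-Y}\right]=(\theta-1)\int_0^1\E\big[(1-v+vY)^{\theta-2}\big]\,dv.
\]
Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\frac{\lambda(\theta)}{\lambda(2)}\ge2-2^{2-\theta}\quad(1<\theta\le2),\qquad\frac{\lambda(\theta)}{\lambda(2)}\le2-2^{2-\theta}\quad(2\le\theta\le3),
\end{equation}
with equality at $\theta=3$. The first bound yields $\lambda(\theta_0)\ge\frac12\lambda(2)$ and $\mathfrak h\ge2\lambda(2)\log2$.

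The strictly concave function $\lambda(\theta)-\theta\lambda(2)/2$ vanishes at $2$ and $3$. Hence $\gamma>\lambda(2)/2$, the maximum is attained in $(2,3)$, and $\lambda(\theta_*)\le\lambda(3)\le\frac34$. The tangent line at $\theta=\frac52$ shows that, for $\theta\ge2$,
\[
2-2^{2-\theta}\le0.068+0.491\,\theta\le0.525\,\theta.
\]
Thus $\gamma\le0.525\lambda(2)$, and $t_*/t_{\rm ent}=\mathfrak h/\gamma>2.6$. \qed

\subsection{The stationary law}

\begin{lemma}\label{lem:stat}
Let $\xi\sim\pi$. Almost surely all its coordinates are positive. Moreover:
\begin{enumerate}
\item For each integer $q\ge1$, $\sup_n\E[\xi(1)^q]<\infty$.
\item For some $\kappa\in(0,1)$, $\P(\xi(1)<v)\le Cv^\kappa$ for all $v\ge1/n$.
\item For fixed $0<c<K$, whp every subinterval of $[c,K]$ of length $h/4$ contains at least $n^{0.03}$ coordinates of $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Stationarity and exchangeability give
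\begin{equation}\label{eq:fixed}
\E[\varphi(\xi(1))]=\E\big[\varphi\big(X(\xi(1)+\xi(2))\big)\big].
\end{equation}
With $\varphi=\one_{\{0\}}$, this shows that if one coordinate vanishes then almost surely all do, which is impossible.

(1) For $\theta\ge1$ and $u,v\ge0$,
\begin{equation}\label{eq:binom}
(u+v)^\theta\le u^\theta+v^\theta+C_\theta(u^{\theta-1}v+uv^{\theta-1}).
\end{equation}
Also $\E[\xi(1)^{q-1}\xi(2)]\le\frac n{n-1}\E[\xi(1)^{q-1}]$, because the total energy is $n$. Thus \eqref{eq:fixed} gives $\lambda(q)\E[\xi(1)^q]\le C_q\E[\xi(1)^{q-1}]$, and we conclude by induction.

(2) Let $M=\|\xi\|_2^2$, and let $M'$ be its value after one update. A direct computation gives
\[
\E[M'-M\mid\xi]=-\lambda_n(M-\E M),\qquad\text{with }\lambda_n\ge2\lambda(2)/n.
\]
By stationarity and (1), $2\lambda_n\mathrm{Var}(M)=\E[(M'-M)^2]\le C$. So $M\le Cn$ with probability $1-O(1/n)$. By the Paley--Zygmund and Markov inequalities, there are constants $c_0,K_0>0$ such that
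\begin{equation}\label{eq:bulk}
\P\big(\#\{x:\xi(x)\in[\tfrac12,K_0]\}\ge c_0n\big)=1-O(1/n).
\end{equation}
Take $\varphi(v)=(v\vee n^{-1})^{-\kappa}$ with $\kappa<1$. We have $\varphi(Xs)\le X^{-\kappa}\varphi(s)$ and
\[
\varphi(\xi(1)+\xi(2))\le\varphi(\xi(1))\one_{\{\xi(2)<1/2\}}+2^\kappa.
\]
Average over the choice of the second site. Then \eqref{eq:fixed} and \eqref{eq:bulk} yield
\[
\E[\varphi(\xi(1))]\le\E[X^{-\kappa}]\big((1-c_0/2)\E[\varphi(\xi(1))]+C\big).
\]
For small $\kappa$ we have $\E[X^{-\kappa}](1-c_0/2)<1$. So $\E[\varphi(\xi(1))]\le C$, which proves (2).

(3) There is an open interval $O\subset(\frac12,1)$ such that $f$ is bounded away from zero on $O'=O\cup(1-O)$. Fix $z>0$ and $v\in O'$. Suppose that a positive fraction of the sites have energies in a small neighborhood $I$ of $z$.

Among the next $n$ updates, consider those joining two such sites, neither of which is involved in any other of these $n$ updates. Their number has mean of order $n$, and it changes by $O(1)$ when one pair is changed. So it is of order $n$ whp. Given the pairs, the first outputs of these updates are independent. If $I$ is small enough, their densities are bounded below on a fixed neighborhood of $2vz$.

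Since $nh=n^{0.04}$, Chernoff's bound shows that whp each interval of length $h/4$ in that neighborhood receives at least $n^{0.03}$ outputs. Also, each fixed subinterval receives a positive fraction of the sites.

We may iterate this step. If $z'=z\prod_{i=1}^J(2v_i)$ with all $v_i\in O'$, then a positive fraction of energies close to $z$ produces, after $Jn$ updates, the desired property close to $z'$. The set $\log(2O')$ contains an interval of positive numbers and an interval of negative numbers. So, for one sufficiently large $J$, such a representation exists for all $z\in[\frac12,K_0]$ and all $z'\in[c,K]$. Compactness in $z$ and then in $z'$, together with \eqref{eq:bulk} and stationarity, completes the proof.
\end{proof}

\subsection{The schedule}

\begin{lemma}\label{lem:core}
One can choose $k,\ell,p$, depending only on the law of $X$, so that whp:
\begin{enumerate}
\item the schedule is admissible;
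\item every site of $S'$ meets, in the first half of the final window, some $y\in S$ with $\xi_{T_0}(y)\ge n^{-0.005}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $k=\lceil800/\kappa\rceil$, with $\kappa$ from Lemma \ref{lem:stat}. Whp the fraction of sites with $\xi_{T_0}<n^{-0.005}$ is at most $n^{-\kappa/400}$. The vector $\xi_{T_0}$ is exchangeable and independent of the schedule of the final window. So, conditionally on the bound just stated, $k$ prescribed sites all have such small energies with probability at most $n^{-2}$. A union bound gives (2).

Next we show that $U\neq\emptyset$ whp. The number of updates of a site in either half is asymptotically Poisson with mean $2\ell$. In particular, the bound $m_n$ holds whp. The weak law of large numbers for local statistics of a sparse random graph shows that $|S'|/n$ converges in probability. Its limit exceeds $0.999$ if $\ell$ is large and then $p\le0.01$ is small.

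Condition on the first half and on the rough updates of the second half. The remaining pairs are independent and uniform. Given its number of edges, $G$ is therefore a uniform random graph on $S'$, with mean degree converging to a constant at least $\ell$. For large $\ell$, its giant component has at least $0.99n$ vertices whp. The lazy random walk on the giant component of a supercritical Erd\H os--R\'enyi graph with bounded mean degree has mixing time $O(\log^2n)$ whp \cite{BKW,FR}. Its relaxation time is then $O(\log^2n)$, which implies \eqref{eq:poinc}.

Finally, assume $|Z_{T_0}|\le n/100$. As $t$ decreases, $|Z_t|$ moves from $z$ to $z-1$ and to $z+1$ with respective probabilities
\[
(1-p)\,\frac{2z(n-z)}{n(n-1)}\qquad\text{and}\qquad p\,\frac{2z(n-z)}{n(n-1)}.
\]
The probability that it ever exceeds $n/50$ is exponentially small in $n$. Until that happens, its expectation contracts by a factor at most $1-1.8/n$ per step. By \eqref{eq:T}, $Z_0=\emptyset$ whp.

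Given $Z_t$, update $t$ has type other than 0 with probability at most $2|Z_t|/n$. Thus the sum in \eqref{eq:adm}, restricted to the event that $|Z_t|$ stays below $n/50$, has expectation $O(n)$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Mixing of the labels}

For a probability measure $\mu$ on $\Delta$, let $\mu^{\rm sym}$ be its average over all permutations of the sites.

\begin{lemma}\label{lem:labels}
Let $|B|\le n^{0.9}$, and let $\bar\mu$ be the average of $\mu_T^{\eta_0\circ\tau}$ over the permutations $\tau$ that fix $B$ pointwise. Then $\|\bar\mu-\bar\mu^{\rm sym}\|_{\TV}=o(1)$.
\end{lemma}

\begin{proof}
Let $\eta$ be an SRM started at $\eta_0$, and let $\tau_0$ be uniform among the permutations fixing $B$ pointwise. Using independent fair coins, let $\tau_t$ be either $\tau_{t-1}$ or $(x_t\,y_t)\circ\tau_{t-1}$. By the symmetry of $X$, the process $\eta_t\circ\tau_t$ is an SRM, and its law at time $T$ is $\bar\mu$.

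It suffices to show that, given the updates, $\tau_T$ is close to uniform. Given its restriction to $B$, it is exactly uniform. So we only need to study that restriction.

Let $r=|B|$, and let $N$ be the number of ordered $r$-tuples of distinct sites. Let $\Pi_t=\frac12(I+(x_t\,y_t))$, acting on functions of such tuples. The conditional law of $\tau_T|_B$ is $\Pi_T\cdots\Pi_1e$, where $e$ is a point mass. Each $\Pi_t$ is an orthogonal projection, and $\bar\Pi=\E[\Pi_t]$ commutes with all permutations. Integrating out $\Pi_T,\Pi_{T-1},\dots$ in turn, we find that the mean $\chi^2$-distance from the uniform law is
\[
N\,\E\|\Pi_T\cdots\Pi_1e\|_2^2-1=N\langle e,\bar\Pi^Te\rangle-1=\operatorname{tr}(\bar\Pi^T)-1,
\]
where $\bar\Pi^T$ is the $T$-th power.

We use the standard spectral description of random transpositions \cite{DS}. The irreducible representations that occur are indexed by partitions $(n-i,\rho)$, with $0\le i\le r$ and $\rho\vdash i$. If $d_\rho$ is the dimension of $\rho$, such a representation has dimension at most $\binom nid_\rho$ and multiplicity at most $\binom rid_\rho$. On it, $\bar\Pi$ acts as a scalar between $0$ and $1-\frac{i(n-i+1)}{n(n-1)}$. Since $\sum_\rho d_\rho^2=i!$,
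\[
\operatorname{tr}(\bar\Pi^T)-1\le\sum_{i\ge1}\frac1{i!}\left(rn\,e^{-(1-r/n)T/n}\right)^i.
\]
This tends to zero, by \eqref{eq:T} and $rn\le n^{1.9}$.
\end{proof}

\section{Proof of Theorem \ref{thm}}\label{sec:proof}

\subsection{The lower bound}

Run the chain from $n\delta_{x_0}$ in continuous time, with updates at total rate $n/2$. Each site is then updated at rate one. As in \cite{CQS}, we follow \emph{piles} of energy: an update splits a pile of size $z$ into two piles of sizes $Xz$ and $(1-X)z$, one at each updated site. The energy of a site is at least the size of any pile on it.

Consider first the branching process in which piles split independently at rate one, starting from one pile of size $1$. At time $u$, the sum of the $\theta$-th powers of the sizes has mean $e^{-\lambda(\theta)u}$. Let $\Gamma_u$ be the logarithm of the largest size. The Hammersley--Kingman--Biggins theorem \cite{Biggins} states that, almost surely along integer times,
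\[
\Gamma_u/u\to-\sup_{\theta>0}\lambda(\theta)/\theta=-\gamma.
\]
Following the larger child shows that $0\le-\Gamma_u\le P_u\log2$, with $P_u$ Poisson of mean $u$. So the convergence also holds in $L^1$. Fix $L$ such that $\E[\Gamma_L]\ge-(1+\eps/2)\gamma L$.

In the SRM, follow the descendants of the initial pile for a time $L$. Keep only the largest one, and repeat. Within each period, the followed piles evolve as the branching process until two sites carrying followed piles meet. This has probability $O(1/n)$ per period, and so whp it does not happen in $O(\log n)$ periods.

Let $u$ be the first multiple of $L$ exceeding $(1-\eps)\gamma^{-1}\log n$. By the law of large numbers, whp the pile kept at time $u$ has size at least
\[
ne^{-(1+3\eps/4)\gamma u}\ge n^{\eps/5}.
\]
On the other hand, Lemma \ref{lem:stat}(1) gives $\pi(\max_x\xi(x)\ge n^{\eps/5})\to0$. The distance from $\pi$ at the continuous time $u$ therefore tends to one. Whp more than $(1-2\eps)t_*$ updates have occurred by then. By monotonicity, $d(n\delta_{x_0},\lfloor(1-2\eps)t_*\rfloor)\to1$ for every $\eps<\frac12$, which proves the lower bound.

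\subsection{The upper bound}

We first deduce the upper bound from Proposition \ref{prop:cost}. Fix $\eta_0$. The set $B$ has at most $n^{0.9}$ elements. If $\tau$ fixes $B$ pointwise, then $\eta_0\circ\tau$ gives the same $a_0$, and hence the same $\nu$. By Propositions \ref{prop:compare} and \ref{prop:cost}, both $\mu_T^{\eta_0}$ and the measure $\bar\mu$ of Lemma \ref{lem:labels} are within $\delta+o(1)$ of $\nu$. Then $\bar\mu^{\rm sym}$ is within $\delta+o(1)$ of $\nu^{\rm sym}=\pi$. Thus
\[
d(\eta_0,T)\le\|\mu_T^{\eta_0}-\bar\mu\|_{\TV}+\|\bar\mu-\bar\mu^{\rm sym}\|_{\TV}+\|\bar\mu^{\rm sym}-\pi\|_{\TV}\le3\delta+o(1).
\]
Since $\delta$ is arbitrary, $d(T)\to0$.

It remains to prove Proposition \ref{prop:cost}. Take $\delta\le\eps/2$. All drift computations below are made on admissible schedules, using Lemma \ref{lem:forward}. The number $n'$ of free sites then lies in $[0.98n,n]$. Let $N_t$ be the number of updates up to time $t$ that are not of type 0, so that $N_t\le n\log\log n$. Throughout, $\langle a_t\rangle\le1$ and $\sum_xw_t(x)=-\sum_xa_t(x)$.

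\subsubsection{Decay of the peaks}

Call a site $x$ \emph{active} if $a_t(x)>0$. Put $H_t=\xi_t+a_t$ and, for $\theta\in\{\theta_0,\theta_*\}$,
\[
V_t(\theta)=\sum_{x\text{ active}}(H_t(x)\vee K)^\theta.
\]
This quantity bounds both the number of active sites and $\|a_t\|_1$. It is either $0$ or at least $1$, and $V_0(\theta)\le(2n)^\theta$ for large $n$.

Let $\psi(z)=\P(Xz<c)$, a non-increasing function, and define
\[
D_t=C_0\left(\frac{1+\langle\xi_t^3\rangle}K+\langle\psi(\xi_t)\rangle+\one_{\{t\text{ is not dense}\}}\right),
\]
where $C_0$ is a sufficiently large constant, independent of $c$ and $K$.

\begin{lemma}\label{lem:V}
At an update of type 0,
\[
\E[V_t(\theta)\mid\cF_{t-1}]\le\Big(1-\frac{2\lambda(\theta)-D_{t-1}}n\Big)V_{t-1}(\theta).
\]
At any other update $t\le T_0$, $V_t(\theta)\le V_{t-1}(\theta)$.
\end{lemma}

\begin{proof}
The second statement is immediate from the construction. For the first, we omit the index $t-1$ and write $\widehat H=H\vee K$.

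Nothing changes unless one of the updated sites $x,y$ is active. In that case their new values of $H$ are $X(H(x)+H(y))$ and $(1-X)(H(x)+H(y))$. If one of these is at most $K$, then the corresponding site is diluted, unless its new energy is below $c$ or time $t-1$ is not dense. A dilution moves every other non-zero value of $a$ that it displaces to a site of no larger energy, so it does not increase the other terms of $V$.

Given $x,y$, the two outputs therefore contribute on average at most
\begin{equation}\label{eq:outputs}
(1-\lambda(\theta))(H(x)+H(y))^\theta+2K^\theta\big(\psi(\xi(x)+\xi(y))+\one_{\{\text{not dense}\}}\big).
\end{equation}
If both sites are active, we bound the first term by \eqref{eq:binom}. If only $x$ is active, then $H(y)=\xi(y)$, and we use $(u+v)^\theta\le u^\theta+C(u^{\theta-1}v+v^\theta)$. In both cases, since $\widehat H\ge K>1$, the expression \eqref{eq:outputs} is at most
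\[
\one_{\{x\text{ active}\}}\widehat H(x)^\theta\left(1-\lambda(\theta)+C\,\frac{1+H(y)+\xi(y)^3}K+2\psi(\xi(y))+2\cdot\one_{\{\text{not dense}\}}\right)
\]
plus the same expression with $x$ and $y$ exchanged. Subtract the old contributions of $x$ and $y$, and average over pairs of free sites. Since $\langle H\rangle\le2$, the claim follows.
\end{proof}

We now choose $c$ and $K$. The set $Z_t$ is independent of $\xi_t$ and uniform given its size. Partition $[c,K]$ into intervals of length between $h/4$ and $h/2$. By Lemmas \ref{lem:stat}(3) and \ref{lem:core} and a union bound, whp each of them contains the energies of at least three free sites. So, for fixed $c$ and $K$, time $t$ is dense whp, uniformly in $t\le T_0$.

By Lemma \ref{lem:stat}(1)--(2), we can then take $K$ so large and $c$ so small that
\[
\E\sum_{t\le T_0}D_t\le\delta^2n\log n\qquad\text{for all large }n.
\]
By Lemma \ref{lem:V}, the process
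\[
V_t(\theta)\exp\Big(\frac1n\Big[2\lambda(\theta)t-\sum_{s<t}D_s-2N_t\Big]\Big)
\]
is a non-negative supermartingale. Let $\tau$ be the first time $t\le T_0$ at which one of the bounds
\begin{equation}\label{eq:stop}
\sum_{s\le t}D_s\le\delta n\log n,\qquad V_t(\theta)\le n^{\theta+2\delta}e^{-2\lambda(\theta)t/n}\quad(\theta=\theta_0,\theta_*)
\end{equation}
fails, with $\tau=\infty$ if there is no such time. Markov's inequality and the maximal inequality give
\begin{equation}\label{eq:tau}
\P(\tau\le T_0)\le\delta+o(1).
\end{equation}

Since $\lambda(\theta_*)=\gamma\theta_*\le\frac34$ and $\theta_*>2$, for $t<\tau$ we have
\[
V_t(\theta_*)\le n^{2\delta-\eps\theta_*}e^{2\lambda(\theta_*)(T-t)/n}\le n^{-\eps}e^{1.5(T-t)/n}.
\]
An update $t$ of type 1 involves an active site with conditional probability at most $3V_{t-1}(\theta_*)/n$. By \eqref{eq:adm}, the probability that this happens at some $t\le\tau$ is $O(n^{-\eps}\log\log n)$. Also, on $\{\tau=\infty\}$ we have $V_{T_0}(\theta_*)=O(n^{-\eps})$, which forces $a_{T_0}=0$. Together with Lemma \ref{lem:core}, this shows that
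\begin{equation}\label{eq:nohalt}
\P(\tau=\infty\text{ and the construction halts})=o(1).
\end{equation}

\subsubsection{Decay of the diffuse part}

The costs involve division by energies, which may be very small. We therefore also keep track of
\[
r_t(x)=\one_{\{\xi_t(x)<c\}}\min\Big\{1,\frac{w_t(x)^2}{\xi_t(x)^2}\Big\},\qquad R_t=\sum_xr_t(x).
\]

\begin{lemma}\label{lem:Q}
There is $\omega>0$, independent of $n$, such that $Q_t=\|w_t\|_2^2+\omega R_t$ has the following properties. At an update of type 0,
\[
\E[Q_t\mid\cF_{t-1}]\le\Big(1-\frac{2\lambda(2)-\delta-D_{t-1}}n\Big)Q_{t-1}+\frac{C_*h}n\,V_{t-1}(\theta_0)^2.
\]
At any other update $t\le T_0$,
\[
\E[Q_t\mid\cF_{t-1}]\le\Big(1+\frac{C_*}n\Big)Q_{t-1},\qquad\E[\cost_t\mid\cF_{t-1}]\le\frac{C_*}n\,Q_{t-1}.
\]
\end{lemma}

\begin{proof}
We omit the index $t-1$ and write $V=V(\theta_0)$. Consider an update of type 0, and let $w'$ be the new vector before any dilution. Then
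\[
\E\|w'\|_2^2-\|w\|_2^2=-\frac{2\lambda(2)}{n'}\|w\|_2^2+4\E[X^2]\,\frac{(\sum_xw(x))^2-\|w\|_2^2}{n'(n'-1)}.
\]
Here $|\sum_xw(x)|\le V$, so the last term is at most $ChV^2/n$.

Dilutions occur with probability at most $3V/n$. By \eqref{eq:u}, they increase the norm of $w'$ by at most $2\sqrt{Kh}$. Since $\|w'\|_2^2\le2\|w\|_2^2$, their contribution to the drift is at most
\[
\frac{C_*V}n\big(\sqrt h\,\|w\|_2+h\big)\le\frac\delta{2n}\|w\|_2^2+\frac{C_*h}nV^2.
\]

Next let $\beta=(w(x)+w(y))/(\xi(x)+\xi(y))$. We claim that
\begin{equation}\label{eq:ratio}
\min\{1,\beta^2\}\le r(x)+r(y)+2c^{-2}\big(w(x)^2+w(y)^2\big).
\end{equation}
If both energies are below $c$, this holds because $\beta$ is a convex combination of $w(x)/\xi(x)$ and $w(y)/\xi(y)$. Otherwise the denominator of $\beta$ is at least $c$.

After the update, both sites have ratio $w'/\xi_t=\beta$. Each has energy below $c$ with probability at most $\min\{\psi(\xi(x)),\psi(\xi(y))\}$. Dilutions do not touch sites of energy below $c$. Hence
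\[
\E[R_t\mid\cF_{t-1}]\le\Big(1-\frac{2-C\langle\psi(\xi)\rangle}n\Big)R+\frac C{c^2n}\|w\|_2^2.
\]
Taking $\omega=\delta c^2/(2C)$ proves the first assertion.

At an update of type 1 that does not halt, $\cost_t=\min\{1,\beta^2\}$. The quantity $\|w\|_2^2$ grows by at most $w(x)^2+w(y)^2$. Since $1-X_t\ge b$, the quantity $R$ grows by at most $b^{-2}\cost_t$. Averaging \eqref{eq:ratio} over free pairs gives the second assertion. In types 2 and 3, $Q$ is unchanged and the cost is zero.
\end{proof}

Condition on an admissible sequence of types, and set
\[
Y_t=\exp\Big(\frac1n\Big[(2\lambda(2)-\delta)t-\sum_{s<t}D_s-C_*N_t\Big]\Big),
\]
with $C_*$ large enough. By the definition of $B$ and Lemma \ref{lem:stat}, $\E[Q_0]=O(n^{1.1})$. Since $2\lambda(\theta_0)\ge\lambda(2)$, the bounds \eqref{eq:stop} imply that, for $s<\tau$,
\[
Y_{s+1}V_s(\theta_0)^2\le Cn^{2\theta_0+4\delta}.
\]
Summing the inequalities of Lemma \ref{lem:Q} gives, for $t\le T_0$ and large $n$,
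\[
\E[Y_tQ_t;\,\tau\ge t]\le\E[Q_0]+\frac{C_*hT}n\,n^{2\theta_0+4\delta}\le n^{2\theta_0-0.96+5\delta}.
\]
On $\{\tau\ge t\}$ we have $Y_t\ge n^{-C\delta}e^{2\lambda(2)t/n}$. As $2\theta_0-0.96<1.871$, for small enough $\delta$ we obtain from \eqref{eq:T} that
\begin{equation}\label{eq:Qbound}
\E[Q_t;\,\tau\ge t]\le n^{1.88}e^{-2\lambda(2)t/n}\le n^{-0.02}e^{(T-t)/n}.
\end{equation}
By Lemma \ref{lem:Q} and \eqref{eq:adm}, the expected cost of the updates $t\le\tau\wedge T_0$ is at most $C_*n^{-0.02}\log\log n$. Hence, outside an event of probability $o(1)$, on $\{\tau=\infty\}$ we have
\begin{equation}\label{eq:atT0}
\sum_{t\le T_0}\cost_t\le n^{-0.018},\qquad Q_{T_0}\le n^{-0.018}.
\end{equation}

\subsubsection{The final window}

Assume that the construction has not halted, and that \eqref{eq:atT0} and Lemma \ref{lem:core}(2) hold. A site of $S$ is involved in at most $m_n$ updates of the final window, and all of them are smooth. At each of them it receives at least a fraction $b$ of the energy of the pair. Note that $b^{m_n}=n^{-o(1)}$.

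During the first half, $w_t=w_{T_0}$, and $\xi_t(x)\ge b^{m_n}\xi_{T_0}(x)$ for all $x\in U$. By \eqref{eq:shift}, the total cost of this half is at most
\[
Cm_nb^{-2m_n}\sum_{x\in U}\min\Big\{1,\frac{w_{T_0}(x)^2}{\xi_{T_0}(x)^2}\Big\}\le n^{o(1)}Q_{T_0}.
\]

During the second half, Lemma \ref{lem:core}(2) shows that every $x\in U$ has energy at least $b^{2m_n}n^{-0.005}$. Also
\[
|w_t(x)|\le|w_{T_0}(x)|+\sum_{y\sim x}|j(x,y)|.
\]
By \eqref{eq:flow}, the total cost of this half is at most
\[
Cm_n^2b^{-4m_n}n^{0.01}\big(\|w_{T_0}\|_2^2+\|j\|_2^2\big)\le n^{0.01+o(1)}Q_{T_0}.
\]

Thus $\sum_{t\le T}\cost_t\le n^{-0.008+o(1)}$, which is below $n^{-0.005}$ for large $n$. With \eqref{eq:tau} and \eqref{eq:nohalt}, this gives $\P(\mathcal S^c)\le\delta+o(1)$. Proposition \ref{prop:cost} is proved, and with it Theorem \ref{thm}. \qed

\end{document}
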